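# Hyperbolic 3-manifolds virtually have splittings of distance three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hempel's work and geometrization show that a closed orientable 3-manifold with a Heegaard splitting of distance at least three is hyperbolic. We prove the converse up to finite covers: every closed orientable hyperbolic 3-manifold has a finite cover with a splitting of distance exactly three. Hyperbolicity is therefore characterized by curve complex distance in finite covers. We also find finite covers with open books whose monodromies have arbitrarily large translation distance.

**0. Introduction.** All 3-manifolds will be orientable, and $M$ will be closed and connected. For a compact orientable surface $S$, the vertices of the *curve complex* $C(S)$ are the isotopy classes of essential, non-peripheral simple closed curves. Disjoint curves span an edge, and $d$ is the path metric. The *distance* of a Heegaard splitting $(S;V,W)$ of genus at least two is the least value of $d(x,y)$, where $x$ bounds a disk in $V$ and $y$ bounds a disk in $W$. The distance is at least three exactly when every such pair fills $S$.

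Hempel [He] introduced this distance and proved that it is at most two when $M$ is Seifert fibered or toroidal (see also [T]). By Haken's theorem on reducible manifolds and geometrization [P], a manifold with a splitting of distance at least three is thus hyperbolic. Hempel noted that the converse fails, since many hyperbolic manifolds have splittings of distance two. He also left open whether distance leads to a meaningful invariant of the manifold. In section 6 we show that the converse holds virtually.

**Theorem.** *Every closed hyperbolic 3-manifold has a finite cover with a Heegaard splitting of distance exactly three.*

**Corollary.** *A closed 3-manifold is hyperbolic if and only if some finite cover of it has a splitting of distance at least three.*

The same construction gives:

**Theorem.** *For every $n$, every closed hyperbolic 3-manifold has a finite cover with an open book whose monodromy moves every curve in the page a distance at least $n$.*

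Earlier work points mostly the other way. Lifted splittings tend to be weakly reducible, a fact exploited by Lackenby [L]. In large cyclic covers of a surface bundle, every splitting of bounded genus is weakly reducible [BS]. In a fixed manifold, all splittings of large genus have distance at most two [S]. The familiar constructions of high distance splittings, beginning with those in [He], change the gluing map and hence the manifold. Our splittings are not lifts, and their handlebodies are twisted $I$-bundles.

In section 2 we give a criterion for distance three. It uses the way disks project to the boundary of an $I$-bundle, an idea from [MS] and [JMM]. Related splittings, of distance two, appear in [JR] and [IJK].

In section 3 we construct a fibered cover in which an involution reverses the fibered class, and which is compatible with one of Sun's 2-complexes [Su]. The argument is an equivariant, relative form of Agol's proof of virtual fibering [A1], in the version of Friedl and Kitayama [FK].

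In section 4 we pass to a cover in which the flow can go from place to place while crossing the 2-complex only a bounded number of times. In section 5 this yields a Lipschitz function on a curve complex, somewhat in the spirit of [MT].

The method does not give larger distances, and we leave open:

**Question.** *Is the distance unbounded over the splittings of the finite covers of a closed hyperbolic 3-manifold?*

**1. Preliminaries.** From now on $M$ is hyperbolic. Let $\Gamma$ be the group of a closed hyperbolic 3-manifold. Call a subgroup *small* if it is convex cocompact and of infinite index.

By tameness and the covering theorem [A3], [CG], [C], a finitely generated subgroup of infinite index is small unless it is a closed surface group. So if $b_1(\Gamma)\ge3$, every two-generator subgroup is small. Finitely generated subgroups of $\Gamma$ are separable, and small subgroups are virtual retracts [A2], [HW], [W]. In particular, for $A$ small, any compact subset of $\mathbb H^3/A$ embeds in an intermediate finite cover of $\mathbb H^3/\Gamma$ [Sc].

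**1.1 Lemma.** *Let $A_1,\dots,A_r<\Gamma$ be small and let $C_j\subset\mathbb H^3/A_j$ be compact. There are conjugates of the $A_j$ which generate their free product $A$, such that $A$ is small and the $C_j$ embed disjointly in $\mathbb H^3/\Gamma'$ for some finite index subgroup $\Gamma'\supset A$.*

*Proof.* By induction take $r=2$. Choose a half-space $U_j$ over a small disk in the domain of discontinuity of $A_j$, disjoint from its $A_j$-translates and from the preimage of $C_j$. Pairs of fixed points of elements of $\Gamma$ are dense in $S^2\times S^2$, so some $g\in\Gamma$ carries the complement of $U_2$ into $U_1$. By Klein's combination theorem $A=A_1*gA_2g^{-1}$ is small, and $C_1,C_2$ embed disjointly in $\mathbb H^3/A$. Now use separability. ∎

Let $E$ be a compact irreducible 3-manifold with toral boundary and Thurston norm $x$. We identify $H^1(E)$ with $H_2(E,\partial E)$. A fibered class lies in an open cone $\mathcal C$ of fibered classes. There is a linear functional $e\le x$, given by the Euler class of the fibers, with $\overline{\mathcal C}=\{e=x\}$ [Th].

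Call an oriented surface $T$ without disk or sphere components *positive* if $e(T)=-\chi(T)$. Its class then lies in $\overline{\mathcal C}$. Every component $T'$ satisfies $e(T')\le-\chi(T')$, and $e$ is natural under covers. So *every component of the preimage of a positive surface in a finite cover is positive*.

Suppose the monodromy is pseudo-Anosov. By Fried [F], every integral class in $\mathcal C$ is dual to a cross-section of the suspension flow. The return map is pseudo-Anosov, and its foliations are the traces of the stable and unstable foliations of the flow. Classes in $\overline{\mathcal C}$ are therefore non-negative on closed orbits, including those in $\partial E$.

A *symmetric cover* of $M$ is a connected finite cover $N$ with a free involution $\iota$ that commutes with the projection. Thus $N/\iota$ also covers $M$. A class $\alpha$ is *odd* if $\iota^*\alpha=-\alpha$. We need a case of the theorem of Hempel and Jaco [HJ]; see also [CW, Theorem 1].

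**1.2 Lemma.** *Let $\iota$ be a free, orientation preserving involution of $E$. Let $\theta$ be a primitive odd fibered class with fiber $\Sigma$, $\chi(\Sigma)<0$. Then $E/\iota$ is a union of two twisted $I$-bundles with common horizontal boundary $\Sigma$. The monodromy of $\theta$ is the product of their two covering involutions of $\Sigma$.*

**2. Splittings made from $I$-bundles.** The following is a form of a lemma of Masur and Schleimer [MS, §12].

**2.1 Lemma.** *Let $V$ be a twisted $I$-bundle over a compact surface with boundary, with horizontal boundary $\Sigma_V$ and involution $\tau$. Let $\Delta$ be an essential disk whose boundary meets the vertical boundary minimally. Then $\partial\Delta\cap\Sigma_V$ contains essential arcs $\alpha,\beta$, possibly equal, such that $\alpha$ and $\tau\beta$ can be made disjoint.*

*Proof.* Since $\Sigma_V$ is incompressible, $\partial\Delta\cap\Sigma_V$ is a non-empty family of essential arcs. Lift $\Delta$ to the double cover $\Sigma_V\times[0,1]$. Its boundary consists of top arcs and bottom arcs joined by vertical segments. It suffices to find a top arc and a bottom arc whose projections to $\Sigma_V$ can be made disjoint.

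Make the height a Morse function on the interior of $\Delta$, with distinct critical values. Level circles are null-homotopic, so the homotopy class of a level arc changes only at a saddle where two different arcs meet.

The level components that meet $\partial\Delta$ form a tree. Its leaves are the top and bottom arcs. Its other vertices are the saddles just described, each with two edges going up and two going down. If there is no such vertex, the top arc is homotopic to the bottom arc. Otherwise some vertex is adjacent to at least three leaves, hence to a top arc and a bottom arc. Arcs just above and just below a saddle can be made disjoint. ∎

**2.2 Theorem.** *Let $M'$ be a closed 3-manifold containing disjoint solid tori $T_1,T_2$. Suppose their exterior is a union of twisted $I$-bundles $B_V,B_W$ with connected common horizontal boundary $\Sigma$ and involutions $\tau_V,\tau_W$. Assume:*

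*(i) each $\partial T_i$ contains exactly two components of $\partial\Sigma$, each meeting the meridian twice;*

*(ii) $d(c,\tau_V\tau_Wc)\ge20$ for every vertex $c$ of $C(\Sigma)$.*

*Then $V=B_V\cup T_2$ and $W=B_W\cup T_1$ form a Heegaard splitting of distance three.*

*Proof.* By (i), $T_2$ is an $I$-bundle over a Möbius band with vertical boundary $T_2\cap B_V$. So $V$ is an $I$-bundle over a surface with one boundary curve, and is a handlebody. The same holds for $W$.

The splitting surface $S$ is the union of $\Sigma$ with the annuli $B_V\cap T_1$ and $B_W\cap T_2$. Let $a_1,a_2$ be the cores of these annuli. The horizontal boundary of $V$ is $S$ cut along $a_1$, and its involution extends $\tau_V$. That of $W$ is $S$ cut along $a_2$.

The base of $B_V$ contains a non-separating arc with both ends on the boundary curve belonging to $T_1$. The vertical disk over it misses $a_2$. Likewise some essential disk in $W$ misses $a_1$. Since $a_1\cap a_2=\emptyset$, the distance is at most three.

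Suppose an essential curve $c$ misses disk boundaries $x$ of $V$ and $y$ of $W$. As $x$ crosses $a_1$ and $y$ crosses $a_2$, the curve $c$ is neither $a_1$ nor $a_2$. So $c\cap\Sigma$ contains a vertex $\gamma$ of the arc and curve complex of $\Sigma$.

Take the arcs which 2.1 gives for $x$, and cut them along $a_2$. We obtain essential arcs $\alpha,\beta$ of $x\cap\Sigma$ with $\alpha$ disjoint from $\tau_V\beta$. The path $\gamma,\alpha,\tau_V\beta,\tau_V\gamma$ shows that $\tau_V$ moves $\gamma$ at most $3$. The same is true of $\tau_W$, so $\tau_V\tau_W$ moves $\gamma$ at most $6$.

Replacing arcs by boundary curves of their neighborhoods at most doubles the length of a path [MM, Lemma 2.2]. So $\tau_V\tau_W$ moves some vertex of $C(\Sigma)$ at most $14$, contrary to (ii). ∎

**3. Odd fibrations.** We first prepare a tower of covers in which odd classes detect every loop.

**3.1 Lemma.** *There is a finite index subgroup $G_0<\pi_1(M)$ which is the fundamental group of a compact special cube complex $X_0$, and an epimorphism of $G_0$ onto a free group of rank three which kills every hyperplane group of $X_0$.*

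*Proof.* By [KM], [BW] and [A2], a finite index subgroup $G$ is the group of a compact special cube complex with small hyperplane groups. By 1.1, one small subgroup $H$ contains a conjugate of each hyperplane group.

We claim that a non-elementary, hyperbolic, virtually special group $G$, with a quasi-convex subgroup $H$ of infinite index, has a non-elementary, hyperbolic, virtually special quotient in which $H$ is finite. This is a form of Wise's special quotient theorem [W]. We recall the induction on the height $k$ of $H$, to see that the quotient is non-elementary. If $k=0$, then $H$ is finite.

For $k\ge1$, the appendix of [A2], following [AGM1], attaches to $H$ an almost malnormal family of quasi-convex subgroups $P_j$, each commensurable with a subgroup of $H$. Let $\bar G$ be obtained by killing sufficiently deep finite index normal subgroups of the $P_j$. It is shown there that $\bar G$ is hyperbolic, that the image $\bar H$ is quasi-convex of height less than $k$, and that any prescribed finite set of cosets of $H$ remains distinct. By the malnormal special quotient theorem [W], [AGM2], $\bar G$ is virtually special.

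By [AMO], a non-elementary virtually free subgroup can be added to the family $\{P_j\}$. By [O] it embeds in $\bar G$ when the filling is deep enough, so $\bar G$ is non-elementary. Finally, keep $k$ cosets of $H$ distinct. A subgroup of finite index $m$ in an infinite group has height $m$, so $\bar H$ has infinite index. The claim follows by induction.

The final quotient has a torsion-free finite index subgroup which maps onto a free group of rank three [AM]. Let $G_0$ be its preimage. The hyperplane groups of the corresponding cover $X_0$ have finite, hence trivial, image. ∎

Fix an epimorphism $\rho:G_0\to A_4$ onto the alternating group which factors through the free group, and fix an involution $\iota\in A_4$. Every finite index subgroup of $G_0$ has $b_1\ge3$.

**3.2 Lemma.** *Let $G_1<G_0$ have finite index and $\rho(G_1)=A_4$. Let $N_0=\mathbb H^3/(G_1\cap\ker\rho)$, with the deck involution $\iota$. There is a tower $N_0\leftarrow N_1\leftarrow\cdots$ of symmetric covers with compatible involutions such that:*

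*(i) each $N_i\to N_0$ is regular of degree a power of two, and $\bigcap\pi_1(N_i)=1$;*

*(ii) a loop in $N_i$ on which every odd class vanishes lifts to $N_{i+1}$.*

*Proof.* Put $\Gamma_0=G_1$. Given $\Gamma_i$, let $X(i)$ be the corresponding cover of $X_0$. Let $\Gamma_{i+1}$ consist of the loops which cross every hyperplane of $X(i)$ an even number of times. Each $\Gamma_i$ is normal in $\Gamma_0$, with quotient a 2-group. Since $A_4$ has no non-trivial quotient which is a 2-group, $\rho(\Gamma_i)=A_4$. Put $N_i=\mathbb H^3/(\Gamma_i\cap\ker\rho)$. Then $\iota$ acts on every $N_i$.

A hyperplane $H$ of $X(i)$ has twelve two-sided lifts in the cover with group $\pi_1(N_i)$, and $\iota$ exchanges them in pairs. For each lift $H'$ the class $[H']-\iota^*[H']$ is odd. A loop killed by these classes crosses each pair an even number of times, so its projection crosses $H$ evenly. This proves (ii).

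It remains to show that $\bigcap\Gamma_i=1$. Suppose $g\ne1$ lies in the intersection. Take a combinatorial geodesic $e_1\cdots e_m$ in the universal cover of $X_0$, from a vertex to its $g$-translate. Choose $i$ so large that two of these edges which are dual to one hyperplane of $X(i)$ are dual to one hyperplane of $X(i+1)$. The path is closed in $X(i+1)$, so there are such pairs. Take one, $e_a,e_b$, with $b-a>0$ minimal, and let $H$ be their hyperplane in $X(i)$.

Close up the subpath between the midpoints of $e_a$ and $e_b$ by a path in their hyperplane in $X(i+1)$. The image of this loop in $X(i)$ crosses every hyperplane evenly. Hence $e_a$ and $e_b$ cross $H$ in opposite directions. Moreover, for $a<c<b$ the subpath crosses the hyperplane of $e_c$ just once, so that hyperplane meets $H$.

There is no inter-osculation, so we can move $e_a$ across squares until it is adjacent to $e_b$. Hyperplanes neither self-cross nor directly self-osculate, so the resulting geodesic backtracks. This is a contradiction. ∎

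Let $R$ be a norm minimizing surface in a closed irreducible 3-manifold, with no sphere components and no component bounding a solid torus. Split the manifold along $R$, and then along a chosen family of product annuli and disks. The pieces which are not products are the *guts*.

Guts are $\pi_1$-injective and have non-trivial fundamental groups. The surface and its guts pull back to finite covers. If there are no guts, $[R]$ is fibered. Each gut has a complexity in a well-ordered set, due to Gabai. A class is *subordinate* to another if it lies in the closure of the Thurston cone containing the other. This relation is transitive and is preserved by finite covers. These facts and the next lemma are in [FK].

**3.3 Lemma** ([FK, Propositions 4.1 and 4.2]). *Given $R$, its guts, and an integral class $\psi$, there is another such surface $R'$, with $[R']=m[R]+\psi$ for some $m$ and with $[R]$ subordinate to $[R']$. Its guts can be chosen so that each old gut is replaced either by an isotopic copy, or by finitely many guts of lower complexity contained in it. The second alternative holds for every gut on which $\psi$ is non-zero.*

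Sun [Su] showed that, for each $q\ge2$, every closed hyperbolic 3-manifold group has a small subgroup $\pi_1(X_q)$ of the following kind. The complex $X_q$ is obtained from a connected orientable surface with two boundary curves by taking the quotient of each boundary curve by a rotation of order $q$. For $q\ge3$, Johannson's theorem on homotopy equivalences [J] shows that a compact core of $\mathbb H^3/\pi_1(X_q)$ is a book of $I$-bundles with spine $X_q$.

Fix an odd number $p\ge3$, and find $\pi_1(X_{2p})$ inside $\ker\rho$. Let $Y_0$ be the double cover of $X_{2p}$ which is trivial over the surface and non-trivial over both singular circles. It consists of two *circles* and two *sheets* $Z,Z'$. Each sheet has one boundary curve on each circle, wrapping $p$ times.

Orient the sheets so that their boundaries are opposite. Gluing $Z$ to $Z'$ gives a closed oriented surface $Q$ which maps to $Y_0$. Hyperbolic metrics with geodesic boundary on the sheets make $Y_0$ locally CAT$(-1)$ and make $Q\to Y_0$ a local isometry. We also speak of circles and sheets in covers of $Y_0$.

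**3.4 Theorem.** *There are a symmetric cover $N$ of $M$ with $\pi_1(N/\iota)<G_0$, an embedded finite cover $Y\subset N$ of $Y_0$ disjoint from $\iota Y$, and a primitive odd class $\omega\in H^1(N;\mathbb Z)$ with the following properties. Let $K$ be the union of the circles of $Y$ and $\iota Y$.*

*(i) Each component of $Y$ is $\pi_1$-injective, with small fundamental group.*

*(ii) $\omega$ is fibered with pseudo-Anosov monodromy $\varphi$, and $K$ is a union of closed orbits of the suspension flow.*

*(iii) For each sheet $T$ of $Y$, both $T$ and $-\iota T$ are positive in the exterior of $K$.*

*(iv) Some circle $k$ of $Y$ has $\omega(k)=1$. Exactly two boundary curves of sheets are attached to $k$, and each wraps $p$ times.*

*Proof.* Put $H=\pi_1(Y_0)$, and choose a two-generator subgroup $B<G_0$ with $\rho(B)=A_4$. By 1.1 we may assume $H*B$ is small. Choose a finite index subgroup $G_1<G_0$ which contains and retracts onto $H*B$. We also require that $Y_0$ and the convex core of $\mathbb H^3/H$ embed in $\mathbb H^3/G_1$.

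Let $r$ be the retraction. Replacing $G_1$ by the subgroup on which $\rho r$ and $\rho$ agree, we may assume $\rho r=\rho$. Take the tower of 3.2. The complex $Y_0$ has twelve disjoint lifts to $N_0$, and we fix one and again call it $Y_0$. Let $E_0$ be the exterior of the circles of $Y_0\cup\iota Y_0$, and let $E_i$ be its preimage in $N_i$.

*The initial surface.* In $E_0$, join $Z'$ to a parallel copy of $Z$ by annuli near the boundary. This gives an embedded copy of $Q$ disjoint from $Z$. Put
$$R_0=(Z\sqcup Q)\sqcup-\iota(Z\sqcup Q).$$
This surface has one boundary curve on each torus.

The surface $R_0$ is norm minimizing. Indeed, $r$ gives a map from $N_0$ to a wedge of twelve copies of $Y_0$ which is the identity on each lift. A surface homologous to $R_0$ maps with degree $2$ over $Z$ and degree $1$ over $Z'$, and similarly over their $\iota$-translates. Discard its sphere and disk components. Make the map transverse to curves parallel to the boundaries of the sheets, and remove preimage curves which bound disks. Kneser's inequality, applied to the pieces lying over the sheets, shows that the complexity is at least $-\chi(R_0)$.

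The complement of $R_0$ in $E_0$ is $\pi_1$-injective in $N_0$, because its frontier is incompressible in $N_0$. That frontier consists of copies of $Q$, the boundary of a neighborhood of the union of $Z$ with the two circles, and their $\iota$-translates.

*Removing the guts.* Let $\mathcal A_i\subset H^1(E_i;\mathbb Q)$ be spanned by the pullback of $[R_0]$ and the odd classes of $N_i$. We claim that, for some $i$, the pullback of $[R_0]$ is subordinate to a fibered class in $\mathcal A_i$.

To apply 3.3, double each $E_i$ along its boundary and pull classes back by the folding map. This doubles the norm, and a class is fibered if and only if its double is [EN]. Begin with the double of $R_0$, cut along the product annuli $\partial E_0-\partial R_0$. Each initial gut is a copy of a component of $E_0-R_0$. So the groups of all later guts, which lie in lifts of these, inject into $\pi_1(N_0)$.

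At level $i$, apply 3.3 as long as some class of $\mathcal A_i$ is non-zero on some gut. This stops after finitely many steps, since the complexities are well ordered. Then $\mathcal A_i$ vanishes on every gut, so by 3.2(ii) all guts lift homeomorphically to level $i+1$. Pass to that level and continue.

If the guts never disappear, König's lemma gives an infinite chain of guts, each arising from the one before. Their complexity is eventually constant. From then on each is an isotopic copy or a homeomorphic lift of its predecessor. A non-trivial element of $\pi_1(N_0)$ then lies in every $\pi_1(N_i)$, contrary to 3.2(i). This proves the claim.

*The fibration.* Let $\zeta_1,\zeta_2\in H^1(E_i)$ be the pullbacks of $[Z]-[\iota Z]$ and $[Z']-[\iota Z']$. Then $[R_0]$ pulls back to $2\zeta_1+\zeta_2$. The preimage of $R_0$ is norm minimizing and its class lies in the closed fibered cone, so it is positive. Since $\chi(Q)=\chi(Z)+\chi(Z')$, every sheet in (iii) is positive. In particular $\zeta_1$ and $\zeta_2$ lie in the closed cone.

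The class $\zeta_1+\zeta_2$ comes from an odd class of $N_i$. So our fibered class has the form $a\zeta_1+\psi$, with $\psi$ an odd class of $N_i$. Add $a\zeta_2$ if $a\geq0$, and add $|a|\zeta_1$ otherwise. After rescaling, we obtain a primitive odd class $\omega$ of $N_i$ which is fibered on $E_i$, in the same cone. Thus $N_i$ fibers, with the link $K$ of circles transverse to the fibers.

The components of $K$ are homotopic to distinct primitive closed geodesics, because the convex core was embedded. So no solid torus in $N_i$ contains a closed braid of two or more strands made of components of $K$. Since $N_i$ is hyperbolic, the monodromy on $E_i$ is therefore neither reducible nor periodic. It is pseudo-Anosov.

As $p$ is odd and the covering is regular of degree a power of two, each circle still carries exactly two boundary curves of sheets, each wrapping $p$ times. On its boundary torus, $\zeta_1$ and $\zeta_2$ restrict to opposite non-zero classes. Both are non-negative on the closed orbits in that torus, so both vanish on them. These orbits are therefore parallel to the boundaries of the sheets, and meet the meridian $p$ times. So there are at least $p$ prongs at every point of $K$ in the fiber, and the monodromy of the closed fiber is pseudo-Anosov.

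Finally choose a circle $k$ over $Y_0$, oriented so that $q=\omega(k)>0$. Let $N$ be the $q$-fold cyclic cover of $N_i$ dual to $\omega$. Its deck group over $N_i/\iota$ is dihedral, and we rename a reflection in that group $\iota$. Let $Y$ be the preimage of $Y_0$, and replace $\omega$ by $\omega/q$. The circle $k$ lifts homeomorphically, which gives (iv). ∎

**4. Isolating the binding.** Keep the notation of 3.4, and let $F$ be the fiber. Call the unstable direction *horizontal* and the stable direction *vertical*.

Choose a Markov partition for $\varphi$. Let $\Phi$ be the directed graph with a vertex for each rectangle, and an edge from $R$ to $R'$ for each component of $\varphi(\operatorname{int}R)\cap\operatorname{int}R'$. Map $\Phi$ into $N$ by sending an edge to a path which runs in $R$, follows the flow for unit time, and then runs in $R'$. For a cover $N'$ of $N$, let $\Phi(N')$ be the pullback. Its vertices are the lifted rectangles.

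An arc in a rectangle *crosses it horizontally* if it joins the two vertical sides. Vertical crossing is defined in the same way. Along an edge of $\Phi$, part of any horizontal crossing flows forward to a horizontal crossing, and part of any vertical crossing flows backward to a vertical crossing. We use three further properties.

(a) The graph $\Phi$ is aperiodic. For $N'$ a finite cover, $\Phi(N')$ is strongly connected, because the lifted flow is transitive. By separability, $\pi_1(\Phi)\to\pi_1(N)$ is then onto. So $\Phi(\mathbb H^3)$ is connected and quasi-isometric to $\mathbb H^3$.

(b) Directed paths in $\Phi(\mathbb H^3)$ are uniform quasi-geodesics, because $\omega$ integrates to $1$ along each edge.

(c) For a finite set of vertices in any $\Phi(N')$, the numbers of edges entering and leaving it are within a fixed ratio of each other. Indeed, weight an edge from $i$ to $j$ by $l_ir_j$, where $l,r$ are the left and right Perron–Frobenius eigenvectors. The weights entering and leaving each vertex then have equal sums.

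**4.1 Lemma.** *There is a constant $D>1$, exceeding the diameters of the lifted flow boxes of the edges, with the following property. Let $\sigma$ be an arc in a lift of $F$ to $\mathbb H^3$, transverse to both foliations, whose endpoints are singular points or lie over $K$. Let $x$ lie in the union $\hat\sigma$ of the flow lines through $\sigma$. Then the ball of radius $D$ about $x$ contains a rectangle which is crossed, horizontally or vertically, by an arc in $\hat\sigma$. This arc is joined to $x$ by a path in $\hat\sigma$ inside the ball, along which $|\int\omega|\le D$.*

*For fixed $\sigma$, the crossing can be taken horizontal if $x$ is far enough forward, and vertical if $x$ is far enough backward.*

*Proof.* Flow $x$ for less than unit time into a lift of $F$, and replace $\sigma$ by its trace on that lift. Its endpoints are distinct, so the sum of its horizontal and vertical measures is at least a fixed $\ell>0$. Take a subarc starting at $x$ for which the sum is $\ell/2$. Suppose its horizontal measure is at least $\ell/4$. This is automatic when $x$ is far forward, since the vertical measure of $\sigma$ is then tiny.

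The subarc meets boundedly many rectangles, and crosses each side at most once. So it has a piece of definite horizontal measure within one rectangle. For a fixed large $j$, this piece crosses one of the vertical strips into which the $\varphi^{-j}$-image of the partition cuts that rectangle. Flowing for time $j$ gives a horizontal crossing. The other case is symmetric. ∎

**4.2 Lemma.** *There is a function $m(r)$ with the following property. Let $\tilde Y$ be a component of the preimage of $Y\cup\iota Y$ in $\mathbb H^3$, and let $v$ be a vertex of $\Phi(\mathbb H^3)$. There is an infinite directed path starting at $v$ which, for every $r$, stays more than $r$ from $\tilde Y$ after $m(r)$ steps. There is likewise such a path ending at $v$.*

*Proof.* Let $\Lambda$ be the limit set of $\tilde Y$, and let $\partial(v)$ be the set of endpoints of directed rays from $v$. By (b) it suffices to find a point of $\partial(v)$ whose visual distance from $\Lambda$, seen from $v$, has a uniform positive lower bound.

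First, $\partial(v)\not\subset\Lambda$. Otherwise all vertices reachable from $v$ lie within a bounded distance of $\tilde Y$. Modulo the stabilizer of $\tilde Y$, they form a finite set which no edge leaves. By (c) no edge enters it, which is impossible in an infinite connected graph. This handles all $v$ within a given distance of $\tilde Y$, since there are finitely many orbits of such pairs.

Second, the directed loops at the image of $v$ generate $\pi_1(N)$. So their attracting fixed points do not all coincide, and the visual diameter of $\partial(v)$ has a uniform positive lower bound. When $v$ is far from $\tilde Y$, the visual diameter of $\Lambda$ is less than half of this bound, and the conclusion follows. ∎

We now make a complex whose singular circles are far apart. By 3.4(iv), some finite cover of $Q$ maps to $Y$ and contains a simple closed geodesic $a$ which wraps $p$ times around $k$. Given $w>0$, pass to a further cover in which $a$ lifts homeomorphically and has an embedded collar of width $w$. The curve $a$ is non-separating, since $\omega(a)\neq0$.

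Cut along $a$ to get a connected surface $P$. Take the quotient of each boundary curve by the rotation of order $p$. The result is a complex $Y_*$ with two singular circles $k_1,k_2$, each of which maps homeomorphically to $k$. The map $Y_*\to Y$ is a local isometry.

Thus $Y_*$ embeds in $N_*=\mathbb H^3/\pi_1(Y_*)$, and a regular neighborhood of it is a compact core. The boundary of this core consists of two copies of $P$ joined by two annuli, so it is connected. Hence *$N_*$ has one end*. Everything we say about $Y_*$ applies also to $\iota Y_*$.

The universal cover $\tilde Y_*$ is convex in some $\tilde Y$. Call the lifts of $P$ in it *pages*, and the lifts of $k_1,k_2$ *binding lines*. A geodesic of $\tilde Y$ joining different pages meets a binding line, and $\tilde Y$ is quasi-isometrically embedded in $\mathbb H^3$. So there is $r_1>D+2$, *independent of $w$*, such that:

(d) a directed path, or a ball of radius $D$, which stays more than $r_1$ from the binding lines comes within distance $1$ of at most one page.

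Put $r_2=r_1+D\,m(r_1)+D$. The cover $\mathbb H^3/\langle k\rangle$ is the mapping torus of a plane, and $k$ is the suspension of a fixed point. So there is a solid torus $U$ in this cover, with core $k$, which contains the $(r_2+2D)$-neighborhood of $k$. Distinct binding lines are at least $2w$ apart in $\tilde Y$. Fix $w$ so large that the copies of $U$ about $k_1$ and $k_2$ embed disjointly in $N_*$.

Choose a directed loop $g_1$ in $\Phi$ whose periodic point is interior to its initial rectangle. After passing to a power, the vertical and horizontal strips which $g_1$ determines in that rectangle miss its vertical and horizontal sides respectively. By aperiodicity there is a loop $g_2$ at the same vertex whose length is prime to that of $g_1$.

Given a large $r$, apply 1.1 in $\pi_1(N/\iota)$ to $\pi_1(Y_*)$, to $\langle g_1,g_2\rangle$, and to a cyclic subgroup not contained in $\pi_1(N)$. Pull back the double cover $N\to N/\iota$. Because of the third subgroup, the result is connected. It is a symmetric cover $N'$, covering $N$ equivariantly, which contains disjoint embedded copies of:

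- the $r$-neighborhood of $Y_*$ in $N_*$, and its $\iota$-translate;
- lifts of the loops $g_1,g_2$, based at a common vertex $o$.

The *binding* in $N'$ is $K'=k_1\cup k_2\cup\iota k_1\cup\iota k_2$. A vertex of $\Phi(N')$ is *good* if it is more than $r_2$ from $K'$.

Let $E'$ be the exterior of $K'$, and let $z=[P]-[\iota P]\in H^1(E';\mathbb Z)$. Represent $z$ by a closed form $\zeta$, supported within distance $1$ of $P\cup\iota P$, which away from the binding is a Thom form of this surface.

Each page extends, within $\tilde Y_*$, to a properly embedded plane, and this plane separates $\mathbb H^3$. So on a set as in (d), the form coming from $\tilde Y_*$ has a primitive with values in $[0,1]$. Thus:

(e) $|\int\zeta|\le1$ along any path which lies in the embedded neighborhood of $Y_*$ or $\iota Y_*$ and lifts into a set as in (d).

**4.3 Theorem.** *If $r$ is large enough, every good vertex of $\Phi(N')$ is joined to $o$, and from $o$, by a directed path which stays more than $r_1$ from $K'$ and on which $|\int\zeta|\le4$.*

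*Proof.* Let $\Omega_1$ and $\Omega_2$ be the finite sets of vertices within $r_2+D$ of $Y_*$ and $\iota Y_*$. We regard them as lying both in $N'$ and in the infinite covers.

For each good $a\in\Omega_1$, take the forward ray in $N_*$ given by 4.2. By the choice of $r_2$ it stays more than $r_1$ from the binding. It also leaves every compact set. Let $a^+$ be a vertex of the ray after its last visit to $\Omega_1$. Define $b^-$ in the same way from the backward ray at a good $b\in\Omega_1$. These choices do not depend on $r$.

We claim that for large $r$ there is a directed path from $a^+$ to $b^-$ in $\Phi(N')-\Omega_1-\Omega_2$. Suppose this fails for a sequence of covers with $r\to\infty$. In that graph, let $A$ be the set of vertices reachable from $a^+$, and let $B$ be the set from which $b^-$ is reachable. Then $A\cap B=\emptyset$.

Every edge of $\Phi(N')$ which leaves $A$ ends in $\Omega_1\cup\Omega_2$. By (c), the number of edges with exactly one end in $A$ is therefore bounded independently of $r$. The same holds for $B$.

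Restrict to the $r$-neighborhood of $Y_*$ and pass to a convergent subsequence. We obtain disjoint sets of vertices of $\Phi(N_*)$, each with finite edge boundary. Both are infinite, since they contain the tails of the two rays. This is impossible, because $\Phi(N_*)$ is quasi-isometric to $N_*$ and so has one end. The claim follows, for all of the finitely many pairs $a,b$ at once.

Call the resulting path $a\to a^+\to b^-\to b$ a *bridge*. Its middle part misses the support of $\zeta$, so by (e) it has $|\int\zeta|\le2$. For large $r$ it misses $\Omega_2$. Construct bridges for $\Omega_2$ in the same way.

Now take any directed path from a good vertex to $o$. If it meets $\Omega_1$, its first and last vertices in $\Omega_1$ are good, since each is the initial vertex or is adjacent to a vertex outside $\Omega_1$. Replace the part between them by a bridge. Then do the same for $\Omega_2$. The result consists of at most two bridges, together with edges which miss the support of $\zeta$ and stay far from $K'$. Paths starting at $o$ are treated in the same way. ∎

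**5. Translation distance.** Fix such an $N'$. For a positive integer $L$ put
$$\theta=Lz+\omega\in H^1(E';\mathbb Z).$$
This class is odd. It takes the values $\pm Lp$ on the meridians of $K'$. It is primitive, since its values on $g_1$ and $g_2$ are their lengths.

In the exterior of the full preimage of $K$, the class $z$ is a sum of positive surfaces, by 3.4(iii). So $\theta$ lies in the same open fibered cone as $\omega$, and is dual to a cross-section of the flow.

On the boundary tori which do not belong to $K'$, the boundary of this cross-section consists of meridians. Collapsing them gives a connected cross-section $\Sigma$ of the flow on $E'$, where we regard $E'$ as $N'$ blown up along $K'$. The return map $\psi$ is pseudo-Anosov, with at least two prongs at each interior point.

**5.1 Theorem.** *If $L$ is large enough, then for every vertex $c$ of $C(\Sigma)$ and every $n>0$,*
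$$d(c,\psi^nc)\ge\frac{n}{13L}.$$

*Proof.* The infinite cyclic cover $\hat E$ of $E'$ dual to $\theta$ is $\Sigma\times\mathbb R$, with the flow lines as vertical lines. Let $h:\hat E\to\mathbb R$ be a primitive of $\zeta+\omega/L$. The deck generator raises $h$ by $1/L$, and it acts on the space $\Sigma$ of flow lines by $\psi^{\pm1}$. A *good rectangle* in $\hat E$ is a lift of a good vertex. Its height $h(R)$ is the value of $h$ at the corresponding point of the graph.

Give $\Sigma$ the singular flat metric of $\psi$, in which each boundary curve has length zero. Each curve $c$ has a geodesic representative made of saddle connections and arcs of $\partial\Sigma$. Saddle connections are transverse to both foliations. Geodesic representatives of disjoint or equal curves do not cross transversely at non-singular points (see [MT, §2]).

Say that $c$ *crosses* a good rectangle horizontally, or vertically, if some arc of $\sigma\times\mathbb R$ does so, where $\sigma$ is a saddle connection on a geodesic representative of $c$. Define
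$$u(c)=\inf\{h(R):c\text{ crosses }R\text{ horizontally}\},$$
$$s(c)=\sup\{h(R):c\text{ crosses }R\text{ vertically}\}.$$

*Step 1. Both sets are non-empty, and $u(c)\le s(c)+4$.*

Take a geodesic representative of $c$ and a number $t$. On the annulus $c\times\mathbb R$, the level set $h^{-1}(t)$ separates the two ends. So every neighborhood of it contains a loop homotopic to $c$.

Suppose the level set projected into the interiors of the four embedded copies of $U$. Then $c$ would be homotopic in $E'$ into a boundary torus, and so would be peripheral in $\Sigma$. Hence there is a point $x\in\sigma\times\mathbb R$, for some saddle connection $\sigma$ of $c$, such that $h(x)=t$ and $x$ is at least $r_2+2D$ from the binding.

Apply 4.1 at a lift of $x$ to $\mathbb H^3$. The ball of radius $D$ misses the binding, so we get a good rectangle $R$ in $\hat E$ which $c$ crosses. By (e), $|h(R)-t|\le1+D/L\le2$, provided $L\ge D$.

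The crossing can be taken horizontal for $t$ large and vertical for $-t$ large, so both sets are non-empty. For every $t$ we have $u(c)\le t+2$ or $s(c)\ge t-2$. This gives the inequality.

*Step 2. If $c$ and $c'$ are disjoint or equal, then $s(c')\le u(c)+9$.*

Fix paths to and from $o$, as in 4.3, for each of the finitely many good vertices of $\Phi(N')$. Let $\ell_1$ bound their lengths. There is $\ell_2$ such that every $\ell\ge\ell_2$ is the length of a positive word in $g_1,g_2$ beginning with $g_1g_1$. These constants do not depend on $L$, and we take $L\ge2\ell_1+\ell_2$.

Suppose $c$ crosses $R$ horizontally, $c'$ crosses $R'$ vertically, and $h(R')\ge h(R)+9$. In $\Phi(N')$, join the image of $R$ to $o$, and join $o$ to the image of $R'$, by the chosen paths. Let $\ell'\le2\ell_1$ be their total length, and let $I$ be their total $\zeta$-integral, so that $|I|\le8$.

Insert at $o$ a word of length $\ell$ as above. Lifted from $R$, the resulting path ends at a deck translate of $R'$ of height
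$$h(R)+I+(\ell'+\ell)/L.$$
The heights of these translates form a coset of $\frac1L\mathbb Z$, and a translate is determined by its height. So the path ends at $R'$ itself when
$$\ell=L\big(h(R')-h(R)-I\big)-\ell'.$$
This is an integer, and it is at least $L-2\ell_1\ge\ell_2$. So this choice is available.

All flow boxes along the path miss the binding. Carry the crossing by $c$ forward, and the crossing by $c'$ backward, to the lift of $o$ between the two initial copies of $g_1$. There $c$ crosses horizontally within a strip missing the horizontal sides, and $c'$ crosses vertically within a strip missing the vertical sides.

The two arcs therefore meet at an interior point of the rectangle. They project to straight segments in $\Sigma$, and they are not collinear. This is a transverse crossing at a non-singular point, which is a contradiction.

*Conclusion.* Step 2 with $c=c'$, together with Step 1, shows that $u(c)$ and $s(c)$ are finite. For disjoint $c,c'$ we get
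$$u(c')\le s(c')+4\le u(c)+13.$$
So $u$ is $13$-Lipschitz on $C(\Sigma)$. Since $|u(\psi^nc)-u(c)|=n/L$, the theorem follows. ∎

**6. The covers.**

**6.1 Theorem.** *Every closed hyperbolic 3-manifold $M$ has a finite cover with a Heegaard splitting of distance exactly three.*

*Proof.* Carry out the construction with an odd $p\ge521$. Let $L$ be a multiple of $2p$ large enough for 5.1, and put $n=Lp/2$.

The class $\theta$ is $\pm2n$ on the meridians of $K'$. So $\theta$ modulo $n$ defines an unbranched $n$-fold cyclic cover $N''$ of the closed manifold $N'$. As $\theta$ is odd, the deck group of $N''$ over $N'/\iota$ is dihedral. Let $\iota''$ be a reflection in it, and put $M'=N''/\iota''$. This is a finite cover of $M$.

Let $E''\subset N''$ be the preimage of $E'$. It fibers with class $\theta/n$, fiber $\Sigma$ and monodromy $\psi^n$. By 5.1, this monodromy moves every curve a distance at least $p/26>20$.

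Let $\mu,\lambda$ be a meridian and a longitude on one of the four boundary tori of $E'$. Since $\omega(k)=1$, we have $\theta(\lambda)\equiv\pm1\pmod L$. Every prime dividing $2n$ divides $L$, so $\theta(\lambda)$ is prime to $2n$.

The preimage of this torus in $E''$ is therefore connected, with basis $\mu,n\lambda$. On this basis $\theta/n$ takes the value $\pm2$ and an odd value. So a fiber meets the torus in a single curve, and that curve meets the meridian twice.

The involution $\iota''$ exchanges the four tori in pairs. Hence $M'$ is the union of $E''/\iota''$ and two solid tori. By 1.2, $E''/\iota''$ is a union of two twisted $I$-bundles, and the product of their involutions is $\psi^n$. Their common horizontal boundary lifts to two fibers, so it has two boundary curves on each torus. Both hypotheses of 2.2 hold. ∎

**6.2 Corollary.** *A closed 3-manifold is hyperbolic if and only if some finite cover of it has a splitting of distance at least three.*

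*Proof.* One direction is 6.1. Conversely, a cover with such a splitting is irreducible, and by [He] it is atoroidal and not Seifert fibered. By geometrization it is hyperbolic, and so is any manifold which it finitely covers. ∎

**6.3 Theorem.** *For every $m$, every closed hyperbolic 3-manifold has a finite cover with an open book whose monodromy moves every curve in the page a distance at least $m$.*

*Proof.* Take an odd $p\ge\max(3,13m)$ and a large $L$. Use the cyclic cover of $N'$ of degree $n=Lp$ dual to $\theta$. The class $\theta/n$ is $\pm1$ on every meridian of the preimage of $K'$. So the fibration of the exterior is an open book, with monodromy $\psi^n$. Apply 5.1. ∎

**6.4 Comments.**

1. Applying 6.1 to finite covers of $M$ shows that the covers with a splitting of distance three are cofinal among all finite covers.

2. Increasing $p$ increases the translation distance of $\psi^n$, but not the distance of the splitting. The curves $a_1,a_2$ of 2.2 always give a path of length three. Larger distances would need a further idea.
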